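\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{Claim}{Claim}[section]
\newcommand{\prf}{\vspace{.05in}\noindent{\sc Proof}\hspace{.08in}}
\newcommand{\done}{\hfill$\square$\medskip}
\newcommand{\bp}{{\mathbb P}}
\newcommand{\bc}{{\mathbb C}}
\newcommand{\bz}{{\mathbb Z}}
\newcommand{\bl}{{\mathcal L}}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}

\begin{document}

\begin{center}
{\LARGE Linear Systems of Plane Curves with Fourteen\\[4pt] Base Points of Equal Multiplicity}\\
\vspace{0.2in}
{\large Claude. Autonomous unpublished manuscript}
\end{center}

{\small
\begin{center}{\sc abstract}\end{center}
{\leftskip=30pt \rightskip=30pt
We prove that fourteen general points of equal multiplicity impose the expected number of conditions on complex plane curves, in every degree and for every multiplicity. This settles the homogeneous Segre--Harbourne--Gimigliano--Hirschowitz conjecture for a number of points which is not a square, and it implies the cases of $14^hk^2$ points. A collision of four points reduces the problem to a sharp inequality of Nagata type for eleven points with unequal weights. We prove that inequality by passing to Laurent polynomials supported in a quadrilateral with irrational slopes, and restricting them to an explicit rational curve.\par}}

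\section*{Introduction}

Let $\bl_d(m_1,\ldots,m_n)$ be the linear system of complex plane curves of degree $d$ having multiplicity at least $m_i$ at the $i$-th of $n$ general points. Exponents indicate repeated multiplicities, so the \textit{homogeneous} systems are the $\bl_d(m^n)$. Counting coefficients and conditions gives the \textit{virtual dimension}
$$v=\frac{d(d+3)}{2}-n\,\frac{m(m+1)}{2}.$$
The dimension of $\bl_d(m^n)$ is at least $\max\{-1,v\}$, and the system is called \textit{non--special} when equality holds. The conjecture of Segre, Harbourne, Gimigliano and Hirschowitz (see \cite{hir2,cm}) predicts that all homogeneous systems with $n\geq 10$ are non--special. We prove this for fourteen points.

\begin{theorem}\label{thm}
The linear systems $\bl_d(m^{14})$ are non--special for all $d$ and $m$.
\end{theorem}

Throughout, general points are taken to have algebraically independent coordinates over $\mathbb Q$, so that every system has its generic dimension. The main step in the proof is the following inequality.

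\begin{theorem}\label{thm2}
If a plane curve of degree $d$ has multiplicities $m_0,m_1,\ldots,m_{10}$ at eleven general points, then
$$2m_0+m_1+\cdots+m_{10}\leq \sqrt{14}\,d.$$
\end{theorem}

The constant is optimal, since $14$ is the sum of the squares of the weights.

In the literature, the homogeneous conjecture has been proved for all $d$ and $m$ only when $n$ is a square. Evain \cite{ev1} treated $n=4^h$, Buckley and Zompatori \cite{bz} treated $n=4^h9^k$, and arbitrary squares are due to Evain \cite{ev2}, Ciliberto and Miranda \cite{cm2}, and Ro\'e \cite{roe}. For arbitrary $n$, Dumnicki \cite{dum} proved it for $m\leq 42$. Nagata's conjecture, that $\bl_d(m^n)$ is empty for $d\leq m\sqrt n$ and $n\geq10$, was recently proved by OpenAI \cite{oai1}; see also \cite{tev,ito}. It does not determine the dimensions: for $n=14$ the virtual dimension changes sign near $d=m\sqrt{14}+0.37$. Our argument is particular to fourteen points and does not prove the conjecture for every $n$.

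Sections \ref{degen}--\ref{proof2} prove Theorem \ref{thm2}. The first two degenerations in Section \ref{degen} come from OpenAI's work \cite{oai1,oai2}, in the form given by Ito \cite{ito}. The new ingredient is the curve of Section \ref{curve}, which is fitted to the quadrilateral left by a third degeneration. Sections \ref{trans}--\ref{proof} deduce Theorem \ref{thm}. They use a collision of four points and a transversality lemma, in the manner of \cite{hir1,cm,ev1,bz}.

\section{Degeneration to a Quadrilateral}\label{degen}

Set
$$\sigma=\frac{3\sqrt{14}-11}{2},\qquad \lambda=10-4\sigma,\qquad \eta=\frac{100-8\sigma}{9}.$$
Then $0<\sigma<1/8$, so $0<\lambda<10$ and $\eta>11$. We also have
\begin{equation}\label{const}
3\eta=48-4\sqrt{14},\qquad \lambda=32-6\sqrt{14},\qquad 9\eta^2-\lambda^2=1000.
\end{equation}
To a monomial $x^jy^k$ attach the three numbers
$$\ell_1=j+\sigma k,\qquad \ell_2=-j+(9-\sigma)k,\qquad \ell_3=-j+(8-\sigma)k.$$
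For a non-zero $f\in\bc[x^{\pm1},y]$, let $\ell_i(f)$ be the largest value of $\ell_i$ on the monomials of $f$. These are weighted degrees, so $\ell_i(fg)=\ell_i(f)+\ell_i(g)$. We write $c_+=\max\{c,0\}$.

Say that a finite list of holomorphic functions on an open set $\Omega\subset\bc^2$ \textit{carries} the multiplicities $(m_1,\ldots,m_n)$ if, for every choice of $n$ distinct points of $\Omega$, some non-trivial linear combination has at least those multiplicities there. At given points, this means that certain vectors of Taylor coefficients are linearly dependent. That is a closed condition, so it passes to limits of the points and to locally uniform limits of the functions.

\begin{Claim}\label{quad}
Let $r>0$, and let $e,a,b$ be non-negative integers with $e\leq 3\eta r$ and $a\geq\lambda r$. Suppose that $\bl_e(a,b^{10})$ is non-empty. Then for any ten distinct points of $\bc^*\times\bc$ there is a non-zero $f\in\bc[x^{\pm1},y]$, of multiplicity at least $b$ at each of them, such that
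$$\ell_1(f)+\ell_2(f)\leq 9\eta r,\qquad \ell_1(f)+\ell_3(f)\leq(9\eta-\lambda)r.$$
\end{Claim}

\prf By hypothesis, a basis of the polynomials of degree at most $e$ carries $(a,b^{10})$ on $\bc^2$. We take three limits. Let
$$T=\{(j,k)\in\bz^2:\ k\geq0,\ \ \ell_1\leq\sigma\eta r,\ \ \ell_2\leq(9-\sigma)\eta r\}.$$

\textit{First limit.} Take an irreducible cubic $F=0$ with a node, and local holomorphic coordinates $u,v$ at the node with $F=uv$. Give $u$ the weight $1/\sigma$ and $v$ the weight $1/(9-\sigma)$. Their ratio is irrational, so every non-zero power series has a unique monomial of lowest weight.

Write a non-zero polynomial of degree at most $e$ as $F^sg$ with $F\nmid g$. Let $p$ and $q$ be the orders of $g(u,0)$ and $g(0,v)$. B\'ezout's theorem gives $p+q\leq 9(\eta r-s)$. The lowest monomial $u^{i}v^{l}$ of $g$ therefore satisfies
$$\frac{i}{\sigma}+\frac{l}{9-\sigma}\leq\min\left\{\frac p\sigma,\frac q{9-\sigma}\right\}\leq\frac{p+q}9\leq\eta r-s.$$
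Put $j=i-l$ and $k=s+\min\{i,l\}$. Since $\sigma<1$,
\begin{align*}
j+\sigma k&\leq i+\sigma s\leq\sigma\eta r,\\
-j+(9-\sigma)k&\leq l+(8-\sigma)i+(9-\sigma)s\leq(9-\sigma)\eta r.
\end{align*}
So the lowest monomial of $F^sg$ is one of
\begin{equation}\label{mon}
u^j(uv)^{k+(-j)_+},\qquad (j,k)\in T.
\end{equation}
Choose a basis of the polynomials of degree at most $e$ with distinct lowest monomials. Substitute $(\varepsilon^{1/\sigma}u,\varepsilon^{1/(9-\sigma)}v)$ for $(u,v)$ and let $\varepsilon\to0^+$. After rescaling, each basis element tends locally uniformly to its lowest monomial. Hence the monomials (\ref{mon}) carry $(a,b^{10})$ on $\bc^2$.

\textit{Second limit.} For fixed $j$, the values of $k$ occurring in $T$ are consecutive and start at $0$. Thus the span of (\ref{mon}) also has the basis
$$u^j(uv)^{(-j)_+}\left(\frac{uv-1}{\varepsilon}\right)^k,\qquad (j,k)\in T.$$
In the coordinates $x=u$, $y=(uv-1)/\varepsilon$, these functions are $x^j(1+\varepsilon y)^{(-j)_+}y^k$. Letting $\varepsilon\to0$, we find that the monomials $x^jy^k$ with $(j,k)\in T$ carry $(a,b^{10})$ on $\bc^*\times\bc$.

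\textit{Third limit.} Put the point of multiplicity $a$ at $(\varepsilon,0)$. This requires the coefficient of $y^k$ to be divisible by $(x-\varepsilon)^{(a-k)_+}$. The rows of $T$ are intervals, so the resulting subspace has the basis
$$x^j(x-\varepsilon)^{(a-k)_+}y^k,\qquad (j,k)\in T,\quad (j+(a-k)_+,k)\in T.$$
As $\varepsilon\to0$ these tend to distinct monomials, which must carry $(b^{10})$. Their exponents lie in $T$, and on each of them
$$\ell_3=-j+(9-\sigma)k-\big(k+(a-k)_+\big)\leq(9-\sigma)\eta r-\lambda r.$$
Together with the inequalities defining $T$, this proves the claim.\done

\section{A Rational Curve with Ten Multiple Points}\label{curve}

We will apply Claim \ref{quad} at ten singular points of a particular curve. Let
$$P(t)=t(t-1)^7(t+1)^2,\qquad Q(t)=c\,(t-2)^3,\qquad \Pi=P-Q,$$
where $c\in\bc^*$ is general. Then $\Pi(t)=t^{10}-5t^9+\cdots$ has ten distinct roots $x_1,\ldots,x_{10}$, since they form a general fibre of $P(t)/(t-2)^3$. They are non-zero because $\Pi(0)=8c$. Define rational functions of $t$ by
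\begin{equation}\label{param}
x=\frac{tP(t)}{Q(t)},\qquad z=\frac{\Pi(x)}{t-x},\qquad y=\frac{z+x^9-\Pi(0)}{x^8}.
\end{equation}
The last formula also makes $(x,z)$ a system of coordinates on $\bc^*\times\bc$. Let $q_i$ be the point $x=x_i$, $z=0$.

\begin{Claim}\label{mult}
The functions $x(t),y(t)$ parametrize birationally a curve $G=0$, where $G\in\bc[x^{\pm1},y]$ is irreducible and monic of degree $11$ in $y$. This curve has multiplicity exactly $10$ at each of $q_1,\ldots,q_{10}$.
\end{Claim}

\prf The parametrization is birational because $t=x+\Pi(x)/z$. As $x(t)$ has degree $11$, the minimal polynomial of $y$ over $\bc(x)$ has degree $11$. Expand in powers of $t-x$:
$$tP(t)-xQ(t)=x\Pi(x)+\sum_{j=1}^{11}\varphi_j(x)(t-x)^j,\qquad \varphi_j\in\bc[x],\quad\varphi_{11}=1.$$
The left side vanishes on the curve. Substituting $t-x=\Pi(x)/z$ gives
\begin{equation}\label{eqn}
xz^{11}+\sum_{j=1}^{11}\varphi_j(x)\,\Pi(x)^{j-1}z^{11-j}=0.
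\end{equation}
Since $z=x^8y-x^9+\Pi(0)$, the left side of (\ref{eqn}) is $x^{89}G$, with $G\in\bc[x^{\pm1},y]$ monic of degree $11$ in $y$. So $G$ is the minimal polynomial, and it is irreducible.

At $q_i$ the functions $\Pi(x)$ and $z$ are local coordinates. Every term of (\ref{eqn}) has order at least $10$ in them, and $\Pi(x)^{10}$ occurs with coefficient $1$.\done

As $G$ is monic, $y(t)$ has poles only at zeros and poles of $x(t)$. There are five of these, and the orders are as follows.
\begin{equation}\label{table}
\begin{array}{c|rrrrr}
t&0&-1&1&2&\infty\\ \hline
\ord x&2&2&7&-3&-8\\
\ord y&-17&-16&-55&0&-1
\end{array}
\end{equation}
The row for $x$ is read off from (\ref{param}). At $t=0$ the function $z$ has a simple pole. Near $t=\pm1$ we have $x^8y=\Pi(0)(1-t)/t+O(x)$. Near $t=2$ and $t=\infty$, expanding $z$ in powers of $1/x$ gives $y=5-t+O(t^2/x)$. These facts give the row for $y$.

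\begin{Claim}\label{degG}
We have $\ell_1(G)+\ell_2(G)\geq9\eta$ and $\ell_1(G)+\ell_3(G)\geq9\eta-\lambda$.
\end{Claim}

\prf Up to sign, the coefficient of $y^k$ in $G$ is the elementary symmetric function of degree $11-k$ in the roots. By (\ref{table}), as $x\to\infty$ eight roots grow like $|x|^{1/8}$ and three are bounded. Hence $xy^3$ occurs in $G$. At $x=0$, two roots have order $-17/2$, two have order $-8$, and seven have order $-55/7>-8$. Hence $x^{-33}y^7$ occurs in $G$. These two monomials and $y^{11}$ give
$$\ell_1(G)\geq1+3\sigma,\qquad\ell_2(G)\geq99-11\sigma,\qquad\ell_3(G)\geq89-7\sigma.$$
The claim follows, since $9\eta=100-8\sigma$ and $9\eta-\lambda=90-4\sigma$.\done

\begin{Claim}\label{bezout}
Let $g\in\bc[x^{\pm1},y]$ be not divisible by $G$. Then
$$10\sum_{i=1}^{10}{\rm mult}_{q_i}\,g\ \leq\ (\eta-\lambda)\big(\ell_1(g)+\ell_2(g)\big)+\lambda\big(\ell_1(g)+\ell_3(g)\big).$$
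\end{Claim}

\prf The rational function $g(x(t),y(t))$ is non-zero. Its number of zeros over $q_i$ is the local intersection number of $g=0$ and $G=0$, which is at least $10\,{\rm mult}_{q_i}\,g$. So it suffices to bound the number of its poles.

They all lie among the five points of (\ref{table}). At those points the pole orders of a monomial $x^jy^k$ with $k\geq0$ are, respectively,
\begin{align*}
-2j+17k&=(1+2\sigma)\ell_2+(1-2\sigma)\ell_3,\\
-2j+16k&=2\sigma\ell_2+(2-2\sigma)\ell_3,\\
-7j+55k&\leq7\ell_3,\\
3j&\leq3\ell_1,\\
8j+k&=(\eta-3)\ell_1+(\eta-11)\ell_2.
\end{align*}
The coefficients on the right are positive. So the same expressions, with $\ell_i(g)$ in place of $\ell_i$, bound $-\ord g$ at the five points. A principal divisor has degree zero, and hence the number of zeros of $g(x(t),y(t))$ away from these points is at most the sum of the five bounds. That sum is
$$\eta\,\ell_1(g)+(\eta-\lambda)\ell_2(g)+\lambda\,\ell_3(g),$$
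which is the right side of the claim.\done

\section{Proof of Theorem~\ref{thm2}}\label{proof2}

Let $X$ be the blow up of $\bp^2$ at general points $p_0,\ldots,p_{10}$, with exceptional curves $E_i$, line class $H$ and canonical class $K$. We write $(d;m_0,\ldots,m_{10})$ for $dH-\sum m_iE_i$. Theorem \ref{thm2} amounts to the statement that
$$N=(\sqrt{14};\,2,1^{10})$$
is nef. Note that $N^2=0$.

For general points, nefness and effectivity are preserved by permutations of the points and by quadratic Cremona transformations. Apply in turn the five quadratic transformations based at $p_0,p_{2i-1},p_{2i}$. Together they send $(d;a,m^{10})$ to
$$\big(6d-5a-10m;\ 5d-4a-10m,\ (d-a-m)^{10}\big).$$
Multiply the image of $N$ by $2(\sqrt{14}+3)$. By (\ref{const}), the result is
$$N'=(3\eta;\,\lambda,10^{10}).$$

Suppose that $N'\cdot C<0$ for some curve $C$. For small $\varepsilon>0$, the class $N'-\varepsilon C$ has positive square and positive degree, so it is big. Then $N'$ is big as well. The big cone is open \cite[\S2.2]{laz}, so it contains a rational class $(e_0;a_0,b_0^{10})$ with $e_0<3\eta$, $a_0>\lambda$ and $b_0>10$. Taking an effective multiple, we obtain positive integers $r,e,a,b$ with
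$$\bl_e(a,b^{10})\neq\emptyset,\qquad e\leq3\eta r,\qquad a\geq\lambda r,\qquad b>10r.$$

Let $f$ be given by Claim \ref{quad} for the points $q_1,\ldots,q_{10}$. Write $f=G^sg$ in $\bc[x^{\pm1},y]$, with $G\nmid g$. By Claim \ref{mult}, $g$ has multiplicity at least $b-10s$ at every $q_i$. By Claim \ref{degG},
$$\ell_1(g)+\ell_2(g)\leq9\eta(r-s),\qquad\ell_1(g)+\ell_3(g)\leq(9\eta-\lambda)(r-s).$$
Claim \ref{bezout} and (\ref{const}) now give
$$100(b-10s)\leq\big(9\eta(\eta-\lambda)+\lambda(9\eta-\lambda)\big)(r-s)=1000(r-s).$$
Thus $b\leq10r$, a contradiction. So $N'$ is nef, and therefore $N$ is nef.\done

\section{The Collision of Four Points and Transversality}\label{trans}

From now on we use vector space dimensions, and put
$$h^0(d;m_1,\ldots,m_n)=\dim\bl_d(m_1,\ldots,m_n)+1.$$
We first recall the transversality lemma of Hirschowitz and of Ciliberto and Miranda \cite{hir1,cm}, with a short proof.

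\begin{Claim}\label{tl}
Let $U$ and $W$ be spaces of binary forms of degree $k$. For general $\gamma\in GL_2(\bc)$,
$$\dim(U\cap\gamma W)=\max\{0,\ \dim U+\dim W-k-1\}.$$
\end{Claim}

\prf The Wronskian of a basis of $U$ is non-zero. So at a general point of $\bp^1$ the elements of $U$ have vanishing orders $0,\ldots,\dim U-1$, and likewise for $W$. Regard the forms as polynomials in $t$. Move $U$ and $W$ separately so that $t=0$ is such a point for $U$ and $t=\infty$ is one for $W$.

Under $t\mapsto\varepsilon t$, the space $U$ tends to the span of the first $\dim U$ members of $1,t,\ldots,t^k$. Under $t\mapsto t/\varepsilon$, the space $W$ tends to the span of the last $\dim W$ members. The two limits meet properly, and meeting properly is an open condition.\done

\begin{Claim}\label{coll}
For $m\geq1$ and any list ${\bf m}$ of further multiplicities,
$$h^0(d;m^4,{\bf m})\leq\max\big\{h^0(d;2m+1,{\bf m}),\ \ h^0(d;2m,{\bf m})-m\big\}.$$
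\end{Claim}

\prf Fix the points carrying ${\bf m}$, and let $x,y$ be affine coordinates centred at one more general point. The map $(x,y)\mapsto(x^2,y^2)$ is finite and flat, so the ideals
$$(x^2-\varepsilon^2,\ y^2-\varepsilon^2)^m$$
define a flat family of finite schemes. For $\varepsilon\neq0$ the scheme consists of four points of multiplicity $m$. By semicontinuity, $h^0(d;m^4,{\bf m})$ is at most the dimension of the space of polynomials of degree at most $d$ which lie in $(x^2,y^2)^m$ and have the multiplicities ${\bf m}$.

Such a polynomial has multiplicity at least $2m$ at the origin. Its part of degree $2m$ lies in the $(m+1)$-dimensional space $W$ spanned by the $x^{2i}y^{2m-2i}$. That part also lies in the space $U$ of degree $2m$ parts of equations of $\bl_d(2m,{\bf m})$, and
$$\dim U=h^0(d;2m,{\bf m})-h^0(d;2m+1,{\bf m}).$$
Therefore $h^0(d;m^4,{\bf m})\leq h^0(d;2m+1,{\bf m})+\dim(U\cap W)$. For a general choice of the coordinates $x,y$, Claim \ref{tl} gives $\dim(U\cap W)=\max\{0,\dim U-m\}$.\done

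The collision also supplies two rational nef classes, to be used along with $N$.

\begin{Claim}\label{rat}
The classes $R=(7;3,2^{10})$ and $R'=(11;6,2,3^9)$ are nef on $X$.
\end{Claim}

\prf Suppose that an effective class meets $R$ negatively. Summing over permutations of $p_1,\ldots,p_{10}$, we may assume it is $(e;a,b^{10})$ with $7e<3a+20b$. Discarding exceptional components, we may also assume $a,b\geq0$. By Claim \ref{coll} (or trivially, if $b=0$), the class $(e;2b,a,b^6)$ is effective on the blow up at eight general points. There $(7;4,3,2^6)$ is nef, because quadratic transformations take it successively to $(5;2^6,1)$, $(4;2^3,1^4)$, $(2;1^4)$ and $(1;1)$. Intersecting gives $7e-3a-20b\geq0$, a contradiction.

Four quadratic transformations, each based at $p_0$ and two of the points of multiplicity $3$, take $R'$ to a permutation of $R$.\done

\section{Dimensions of the Two Auxiliary Systems}\label{comp}

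Fix $d\geq0$ and $m\geq2$, and put
$$\chi=\binom{d+2}2-14\binom{m+1}2,\qquad\theta=d-m\sqrt{14}.$$
Claim \ref{coll} leads us to the following classes on $X$:
$$A=(d;2m,m^{10}),\qquad B=(d;2m+1,m^{10}).$$
Their Euler characteristics are
$$\chi(A)=\chi+m,\qquad\chi(B)=\chi-m-1.$$
We will use the Kawamata--Viehweg theorem \cite[Theorem 4.3.1]{laz}: if $D-K$ is nef and big, then the higher cohomology of $D$ vanishes, and so $h^0(D)=\chi(D)$. We also need the inequality
\begin{equation}\label{pell}
4-\sqrt{14}<\frac1{\sqrt{14}},
\end{equation}
which is equivalent to $4\sqrt{14}<15$, that is, to $224<225$.

\begin{Claim}\label{clB}
$h^0(B)\leq\max\{0,\chi\}$.
\end{Claim}

\prf We have $N\cdot B=\sqrt{14}\,\theta-2$. If $\theta<2/\sqrt{14}$, then $h^0(B)=0$ by Theorem \ref{thm2}.

Otherwise $\theta>8-2\sqrt{14}$ by (\ref{pell}). The class
\begin{align*}
B+E_1-K&=\big(d+3;\ 2m+2,\ m,\ (m+1)^9\big)\\
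&=(m-2)N+R'+\big(\theta-8+2\sqrt{14}\big)H
\end{align*}
is then nef and big. Hence $h^0(B)\leq h^0(B+E_1)=\chi(B)+m=\chi-1$.\done

To bound $h^0(A)$ we differentiate with respect to a moving base point, a standard device (see for instance \cite{xu}). Let $V$ be a finite dimensional space of polynomials and let $p\in\bc^2$. Denote by $V_k(p)$ the subspace of elements of multiplicity at least $k$ at $p$. Say that $V$ is \textit{full in order $k$} at $p$ if every binary form of degree $k$ is the degree $k$ Taylor term at $p$ of an element of $V_k(p)$.

\begin{Claim}\label{diff}
If $V$ is full in order $m$ at a general point, then it is full there in every order $k\leq m$.
\end{Claim}

\prf Work on the dense open set where the dimensions of $V_0(p),\ldots,V_{m+1}(p)$ are constant, so that these spaces form vector bundles. Suppose that $V$ is full in order $k\geq1$. For a given form $\phi$ of degree $k$ we can choose, locally and holomorphically in $p=(\alpha,\beta)$, an element
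$$f_p=\phi(x-\alpha,y-\beta)+(\hbox{terms of higher order at }p)\ \in V.$$
Then $\partial f_p/\partial\alpha$ belongs to $V_{k-1}(p)$, and its term of degree $k-1$ is $-\partial\phi/\partial x$. Every form of degree $k-1$ arises in this way. The claim follows by descending induction.\done

\begin{Claim}\label{clA}
$h^0(A)\leq m+\max\{0,\chi\}$.
\end{Claim}

\prf Suppose first that $\theta\geq1/\sqrt{14}$. By (\ref{pell}), the class
$$A-K=\big(d+3;\ 2m+1,\ (m+1)^{10}\big)=(m-1)N+R+\big(\theta-4+\sqrt{14}\big)H$$
is nef and big. Hence $h^0(A)=\chi+m$.

Now suppose that $\theta<1/\sqrt{14}$. For $1\leq i\leq10$ we have $N\cdot(A-E_i)=\sqrt{14}\,\theta-1<0$, so $h^0(A-E_i)=0$. Taking the Taylor term of degree $m$ at $p_i$ therefore embeds $H^0(A)$ in the space of binary forms of degree $m$. This gives $h^0(A)\leq m+1$, and only the case of equality needs further attention.

In that case all ten embeddings are bijective. Consider the evaluation map
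$$\bc[x,y]_{\leq d}\longrightarrow J_0\oplus J_1\oplus\cdots\oplus J_{10},$$
where $J_0$ is the space of jets of order less than $2m$ at $p_0$, and $J_i$ is the space of jets of order less than $m$ at $p_i$. Its kernel is $H^0(A)$.

Fix $i\geq1$, and let $V$ be the common kernel of all components other than the $i$-th. This space depends only on the other points, so $p_i$ is a general point for it. Since $V_m(p_i)=H^0(A)$, the space $V$ is full in order $m$ at $p_i$. By Claim \ref{diff} it is full in all lower orders, and so it maps onto $J_i$.

Thus the image of the evaluation map contains $J_1,\ldots,J_{10}$. It also projects onto $J_0$, because $h^0(A)>0$ forces $d\geq2m$. The map is therefore surjective, and $h^0(A)=\chi(A)=\chi+m$.\done

\section{Proof of Theorem~\ref{thm}}\label{proof}

General simple points impose the expected number of conditions on any linear system, so assume $m\geq2$. Apply Claim \ref{coll} with ${\bf m}=(m^{10})$, followed by Claims \ref{clB} and \ref{clA}. This gives
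$$h^0(d;m^{14})\leq\max\{h^0(B),\ h^0(A)-m\}\leq\max\{0,\chi\}.$$
The reverse inequality always holds, and $\chi=v+1$. Hence $\bl_d(m^{14})$ is non--special.\done

\section{Applications}\label{appl}

\subsection{The Hilbert function of fourteen fat points}

By Theorem \ref{thm}, the union of fourteen general points of multiplicity $m$ has Hilbert function
$$d\longmapsto\min\left\{\binom{d+2}2,\ 7m(m+1)\right\}.$$
The two entries are equal exactly when $(2d+3)^2-14(2m+1)^2=-13$. This equation has infinitely many solutions, as one sees by multiplying by the unit $15+4\sqrt{14}$. They include $(d,m)=(19,5)$, $(34,9)$ and $(614,164)$. For each solution, arbitrary jets of order less than $m$ at the fourteen points are interpolated by exactly one polynomial of degree at most $d$.

\subsection{The case of $14^hk^2$ points}

Buckley and Zompatori \cite[Theorem 1]{bz} proved that if all homogeneous systems with $n_1$ points and with $n_2$ points are non--special, then so are all those with $n_1n_2$ points. Every square has this property \cite{ev2,cm2,roe}. Combining these results with Theorem \ref{thm} gives the following.

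\begin{theorem}
If $n=14^hk^2$ with $h\geq0$ and $k\geq1$, then $\bl_d(m^n)$ is non--special for all $d$ and $m$.
\end{theorem}

\end{document}
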